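# The crossover from anomalous to normal diffusion for slightly supercritical percolation in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the mean square displacement of random walk on the infinite percolation cluster in $\mathbb Z^d$ to first order as $p\downarrow p_c$ and $t\to\infty$, with no relation imposed between $p$ and $t$. We assume $d>6$ and the usual asymptotics of the critical two-point function. The answer is given by one universal scaling function, whose Laplace transform we express through an ordinary differential equation. At one end of the crossover we obtain $\sigma^2(p)\sim C(p-p_c)^2$ with an explicit constant, which sharpens a theorem of Gu, Hutchcroft and Li and removes its restriction to $d\ge9$. At the other end we obtain $\mathbb E|X_t|^2\sim C't^{1/3}$ on the incipient infinite cluster.

## 1. Introduction

### 1.1. Random walk near the critical point

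Consider Bernoulli bond percolation on $\mathbb Z^d$, with an edge between $x$ and $y$ when $0<\|x-y\|_1\le L$. The case $L=1$ is the nearest-neighbour model. For $p>p_c$ let $\mathscr C_\infty$ be the infinite cluster, and put $\theta(p)=\mathbb P_p(0\in\mathscr C_\infty)$ and $\hat{\mathbb P}_p=\mathbb P_p(\,\cdot\mid0\in\mathscr C_\infty)$. Let $X$ be the walk started at $0$ that crosses each open edge at rate one. Averaging over both the walk and the configuration, set
$$m_p(t)=\hat{\mathbb E}_p|X_t|^2 .$$
For fixed $p$ one has $m_p(t)\sim d\sigma^2(p)t$, where $\sigma(p)$ is the diffusivity.

We assume throughout that
$$d>6\qquad\text{and}\qquad\mathbb P_{p_c}(x\leftrightarrow y)\sim A|x-y|^{2-d}\quad\text{as }|x-y|\to\infty.\tag{A}$$
This is known for $L=1$ when $d\ge11$ [FH, Ha], and for every $d>6$ when $L$ is large [HHS].

Gu, Hutchcroft and Li [GHL] proved that $\sigma^2(p)\asymp(p-p_c)^2$ when $L=1$, $d\ge9$ and (A) holds, answering a question of Biskup [Bi]. Their theorem describes $m_p(t)$ up to constants when $t\to\infty$ first. Their simulations [GHL, Figure 1] suggest much more: after rescaling, the functions $m_p$ appear to collapse onto one curve, as in the scaling ansatz of Gefen, Aharony and Alexander [GAA].

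At criticality, Kozma and Nachmias [KN] found the typical intrinsic displacement of the walk, and scaling limits in law are studied in the recent preprint [RW]. As explained in [GHL, Section 1.3], the estimates of [KN] do not give moments, and the available moment bounds lose logarithmic factors.

We prove the collapse, uniformly in time. The normalization uses positive constants $\mathsf m,C_{\rm piv},C_{\rm res},C_{\rm vol}$ from the critical scaling limit of Blanc-Renaudie and Hutchcroft, recalled in Theorem 2.4. Define a correlation length and a crossover time by
$$\xi(p)^2=\frac{p_c}{C_{\rm piv}(p-p_c)},\qquad t_*(p)=C_{\rm res}C_{\rm vol}\,\xi(p)^6 .$$

**Theorem 1.1.** *There is a function $\mathcal F:(0,\infty)\to(0,\infty)$, independent of $d$ and $L$, such that under (A)*
$$\frac{m_p(t)}{\xi(p)^2\,\mathcal F\big(t/t_*(p)\big)}\longrightarrow1$$
*as $p\downarrow p_c$ and $t\to\infty$ in any manner. It is nondecreasing and concave. For a universal $\mathsf c\in(0,\infty)$,*
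$$\mathcal F(T)\sim\mathsf c\,T^{1/3}\quad(T\downarrow0),\qquad\mathcal F(T)\sim\tfrac23T\quad(T\to\infty).$$

**Corollary 1.2.** *Assume (A).*

*(a) As $p\downarrow p_c$,*
$$\sigma^2(p)\sim\frac{2\,C_{\rm piv}^2}{3d\,p_c^2\,C_{\rm res}C_{\rm vol}}\,(p-p_c)^2 .$$

*(b) Under any weak limit of $\hat{\mathbb P}_p$ as $p\downarrow p_c$, that is, on the incipient infinite cluster,*
$$\mathbb E|X_t|^2\sim\mathsf c\,\big(t/(C_{\rm res}C_{\rm vol})\big)^{1/3}\qquad(t\to\infty).$$

**Remark.** These results are unconditional wherever (A) is known. For the nearest-neighbour model with $7\le d\le10$, (A) remains a hypothesis. We obtain no rate of convergence.

### 1.2. The scaling function

The function $\mathcal F$ is the mean height reached by Brownian motion on a supercritical continuum random tree. It can also be described without probability.

**Theorem 1.3.** *For every $\mu>0$, each of the two problems*
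$$s\,v''(s)=\tfrac12v(s)^2\mp v(s)-\mu s,\qquad v(0)=0,\tag{1.1}$$
*has exactly one concave solution $v_\pm\in C^1[0,\infty)\cap C^2(0,\infty)$ that is positive on $(0,\infty)$. Moreover*
$$\int_0^\infty e^{-\mu T}\mathcal F(T)\,dT=\frac1{2\mu^2}\int_0^\infty\big(v_+'(s)^2-v_-'(s)^2\big)\,ds.\tag{1.2}$$

At $\mu=0$, the equation for $v_+$ is a rescaling of Stinchcombe's equation for the Bethe lattice [Sti]. Related equations appear in Stephen's mean-field theory of resistor networks [Ste].

### 1.3. Outline of proof

**A. Passing above $p_c$.** Thinning a critical cluster gives the slightly subcritical scaling limit. Expectations of local functionals are analytic in the rescaled parameter, so Vitali's theorem gives the supercritical limit (Section 3). At scales far below $\xi(p)$, an ergodicity argument identifies the effect of conditioning on $0\in\mathscr C_\infty$ (Section 6).

**B. Uniform integrability.** We approximate a coordinate by a function that is Lipschitz in the graph distance and varies only on a backbone. The martingale decomposition of Lyons and Zheng [LZ] then turns convergence in law into convergence of second moments (Section 7).

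**C. Renormalization.** As in [GHL], we use sprinkling at the correlation length. We prove that any two macroscopic sets of vertices in large clusters are joined by order $\xi^{d-6}$ disjoint paths (Section 4). The union bound over cuts goes back to Ajtai, Komlós and Szemerédi [AKS]. The estimate for one cut uses a BK decomposition related to those of [DT] and [MA], and passing from disjoint paths to conductance is an idea of Chayes and Chayes [CC].

**D. Times beyond $t_*$.** By C, a function of small energy is close to a function of the coarse position alone. This gives the sharp lower bound on $\sigma^2$ (Section 8). Concavity of $m_p$ then controls all times $t\gg t_*$.

### 1.4. Notations

We write $\omega$ for the configuration, $\mathscr C$ for the cluster of $0$, $\mathsf d$ for the graph distance, and $B(x,k)$ for its balls. Put $\Lambda_k=[-k,k]^d\cap\mathbb Z^d$ and
$$\tau(x,y)=\mathbb P_{p_c}(x\leftrightarrow y),\qquad\tau_k(x,y)=\mathbb P_p(\mathsf d(x,y)\le k).$$
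The letter $r$ is a large length scale, $n=\lceil r^2\rceil$, and $Q_z=(rz+[0,r)^d)\cap\mathbb Z^d$. We say that $p=p(r)$ *has parameter* $\lambda$ if $C_{\rm piv}r^2(p-p_c)/p_c\to\lambda$. Constants may depend on the lattice and on a bound for $n|p-p_c|$.

## 2. Percolation background

### 2.1. Basic estimates

Under (A), $\tau(x,y)\asymp(1+|x-y|)^{2-d}$, so $\tau*\tau*\tau$ is bounded. For $p<p_c$ we have, by [AN, BA] and [HMS, Theorem 1.2],
$$\mathbb E_p|\mathscr C|\asymp\frac1{p_c-p},\qquad\mathbb P_{p_c}(|\mathscr C|\ge k)\lesssim k^{-1/2},\qquad\mathbb P_p(0\leftrightarrow\Lambda_k^c)\lesssim k^{-2}e^{-ck\sqrt{p_c-p}}.\tag{2.1}$$

At $p_c$, the expected number of edges leaving a half-space from the cluster of a given vertex in that half-space is uniformly bounded [HMS, Theorem 2.3]. By BK at the first exit from $\Lambda_{Dr}$, restricting to this box therefore lowers $\tau$ on $\Lambda_{2r}$ by at most $C(Dr)^{2-d}$. So there is $D_*$ with
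$$\mathbb P_{p_c}(x\leftrightarrow y\text{ in }\Lambda_{D_*r})\gtrsim r^{2-d}\qquad(x,y\in\Lambda_{2r}).\tag{2.2}$$

Let $\mathcal D$ be a decreasing event. For increasing events $E,E'$ we have $(E\circ E')\cap\mathcal D\subset(E\cap\mathcal D)\circ E'$. Reimer's inequality [Re] gives, for local events,
$$\mathbb P((E\circ E')\cap\mathcal D)\le\mathbb P(E\cap\mathcal D)\,\mathbb P(E').\tag{2.3}$$
If $E$ is always witnessed by at most $k$ open edges and $q\le p$, then retaining each open edge with probability $q/p$ gives
$$\mathbb P_p(E\cap\mathcal D)\le(p/q)^k\,\mathbb P_q(E\cap\mathcal D).\tag{2.4}$$

### 2.2. Arms and intrinsic balls

Let $\mathcal A_k(x)$ be the event that an open simple path of $k$ steps starts at $x$, and write $\mathcal A_k=\mathcal A_k(0)$.

**Lemma 2.1.** *Suppose $|p-p_c|\lesssim1/n$.*

*(a) For $R\ge1$, $\tau_{Rn}\le e^{CR}\tau$, and $\mathbb E_p|B(0,Rn)|^j\le e^{CR}n^{2j-1}$ for $j=1,2$.*

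*(b) $\mathbb P_p(\mathcal A_n)\lesssim1/n$ and $\mathbb E_p[|\mathscr C|\wedge n^2]\lesssim n$.*

*(c) If $p\ge p_c$ and $\mathcal D=\{|B(0,Rn)|\le\delta n^2\}$, then*
$$\mathbb P_p(\mathcal A_{Rn}\cap\mathcal D)+n^{-2}\,\mathbb E_p[|B(0,Rn)|;\mathcal D]\le C_R\sqrt\delta/n .$$

*Proof.* For (a), compare with $q=p_c-1/n$ by (2.4) or by monotonicity, and use $\mathbb E_q|\mathscr C|^2\le(\mathbb E_q|\mathscr C|)^3$.

In the same way, it suffices to prove (c) and the first part of (b) at $p_c$. Let $\mathcal D=\{|B(0,2k)|\le V\}$. On $\mathcal A_{2k}$, at least $k$ vertices $z$ satisfy $\{\mathsf d(0,z)\le k\}\circ\mathcal A_k(z)$. By (2.3) and (2.1),
$$k\,\mathbb P_{p_c}(\mathcal A_{2k}\cap\mathcal D)\le\mathbb E_{p_c}[|\mathscr C|\wedge V]\,\mathbb P_{p_c}(\mathcal A_k)\lesssim\sqrt V\,\mathbb P_{p_c}(\mathcal A_k).$$
Taking $V=\delta k^2$ with $\delta$ small gives $\mathbb P_{p_c}(\mathcal A_{2k})\le C/k+\frac14\mathbb P_{p_c}(\mathcal A_k)$. Hence $\mathbb P_{p_c}(\mathcal A_k)\lesssim1/k$, and the same display gives (c). Finally $|\mathscr C|\wedge n^2\le|B(0,n)|+n^2\mathbf 1_{\mathcal A_n}$. ∎

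A *ghost set* $G$ contains each vertex independently with some probability, which will always be at most $n^{-2}$. A *$k$-arm* from $x$ is an open simple path from $x$ that either has $k$ steps, or has fewer and ends in $G$. By Lemma 2.1, an $n$-arm from $x$ exists with probability $O(1/n)$. In particular $\mathbb P_p(x\leftrightarrow G)\lesssim1/n$.

**Lemma 2.2.** *Let $E$ be determined by the breadth-first exploration from $0$ up to distance $k$, including the ghosts found. Then $\hat{\mathbb P}_p(E)\le\mathbb E_p[|\partial B(0,k)|;E]$, where $\partial B(0,k)$ is the sphere. Consequently*
$$\hat{\mathbb P}_p(E)\le k^{-1}\,\mathbb E_p[|B(0,2k)\setminus B(0,k)|;E].$$

*Proof.* If $0\in\mathscr C_\infty$, some vertex of the sphere is connected to infinity by unexplored edges. Each has conditional probability at most $\theta(p)$ of being so. For the second bound, average over the radii in $(k,2k]$. ∎

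**Lemma 2.3.** *Suppose $|p-p_c|\lesssim1/n$. Let $F(\omega)\in[0,1]$ be increasing, and unchanged when all edges outside $B(0,Rn)$ are closed. Its translates satisfy $\operatorname{Var}\sum_{x\in Q_0}F_x\le C_Rr^{d+2}=o(r^{2d-4})$.*

*Proof.* If $\mathsf d(x,y)>2Rn$, level sets of $F_x$ and $F_y$ that occur do so disjointly. By BK, $\operatorname{Cov}(F_x,F_y)\le\tau_{2Rn}(x,y)$. Sum this using Lemma 2.1(a). ∎

### 2.3. Continuum trees

Let $\mathbb N_\lambda$ be the canonical measure of the tree $(\mathcal T,\mathsf d,\nu,o)$ with branching mechanism $u^2/2-\lambda u$. It carries a tree-indexed Brownian motion $\Phi$ in $\mathbb R^d$, with $\Phi(o)=0$ and covariance $\mathrm{Id}/d$ per unit length. Write $\mathcal T_R$ for the ball of radius $R$ and $Z_R$ for the density of $\nu$ at height $R$. We use the following standard facts [AD, Al, DL, DW].

**(T1)** On $\mathcal T_R$, the measure $\mathbb N_\lambda$ has density $\exp(\lambda Z_R-\lambda^2\nu(\mathcal T_R)/2)$ with respect to $\mathbb N_0$. For $\lambda<0$ it is obtained from $\mathbb N_0$ by cutting at Poisson points of rate $|\lambda|$ per unit length and keeping the root component.

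**(T2)** $\mathbb N_1(\text{height}>R)=2/(1-e^{-R})$, and $\mathbb N_1$ restricted to bounded trees is $\mathbb N_{-1}$. Under $\mathbf P_1=\mathbb N_1(\,\cdot\mid\text{unbounded})$, the tree is a rate-one Yule tree with $\mathbb N_{-1}$-trees grafted at rate one.

**(T3)** Weight $\mathbb N_\lambda$ by a point $z$ chosen from the length measure, and cut at $z$. The part containing $o$ and the part above $z$, both rooted at $z$, have joint measure $\mathbb N_\lambda\otimes\mathbb N_\lambda$, with $o$ distributed according to $\nu$ on the first part. This is the spinal decomposition, read in both directions along the spine.

**(T4)** Mark $\mathcal T$ by a Poisson process of intensity $\kappa\nu$. The $\mathbb N_\lambda$-measure of having a mark is the positive root $a$ of $a^2/2-\lambda a=\kappa$. The root and the marks then span a birth-and-death tree with birth rate $a/2$ and death rate $\kappa/a$.

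**(T5)** The probability measure $\mathbf P_0$ that equals $Z_R\mathbb N_0$ on each $\mathcal T_R$ is the law of Aldous's self-similar tree. This tree has one end and is coded by a two-sided Brownian motion. Shifting the coding time re-roots the tree, preserves $\mathbf P_0$, and is mixing.

Spaces with a root, a measure and a map to $\mathbb R^d$ carry the Gromov–Hausdorff–Prokhorov-function (GHPf) topology. We rescale subgraphs of $\mathscr C$ by using the metric $\mathsf d/(C_{\rm chem}r^2)$, the mass $1/(C_{\rm vol}r^4)$ at each vertex, and the map $x\mapsto x/r$.

**Theorem 2.4** (Blanc-Renaudie and Hutchcroft [BH]). *There are positive constants $\mathsf m,C_{\rm chem},C_{\rm piv},C_{\rm res},C_{\rm vol}$ such that the following holds for every $\delta>0$. On spaces of mass at least $\delta$, $\mathsf mr^2$ times the critical law of the rescaled cluster converges weakly to $\mathbb N_0$ in the GHPf topology. Conditionally on mass at least $\delta$, the number of pivotal edges divided by $C_{\rm piv}r^2$, and the effective resistance divided by $C_{\rm res}r^2$, differ from the rescaled distance by $o(1)$ in probability, uniformly over pairs of vertices.*

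In [BH] this is proved under (A) and a mixing condition (B), which is verified there for large $d$ and for large $L$. Condition (B) follows from (A) by [CCHS], as recorded and used in [GHL, Section 2.5]. Uniformity over pairs follows from the joint convergence at sampled points, since pivotal distance $\le$ resistance $\le\mathsf d$.

### 2.4. Recap of homogenization

We refer to [DFGW, Bi] for these facts. The environment seen from $X$ is stationary and reversible under $\hat{\mathbb P}_p$. The function $m_p$ is concave, and $m_p(t)/t$ decreases to $d\sigma^2(p)$. Moreover $\sigma^2=2\bar{\mathbf a}/\theta$, where the conductivity $\bar{\mathbf a}(p)$ is nondecreasing in $p$ and
$$\bar{\mathbf a}(p)=\inf_u\tfrac12\,\mathbb E_p\sum_y\omega(0,y)\,(u(y)-u(0))^2.\tag{2.5}$$
The infimum is over $u$ such that $u(x)-x_1$ is bounded and stationary.

Let $f$ be a stationary antisymmetric function of oriented edges. Let $S_t(f)$ be its sum along the jumps of $X$, and put $\Gamma(x)=\sum_y\omega(x,y)f(x,y)^2$. By time reversal [LZ], $S_t(f)$ is half the difference of two variables, each distributed as the value at time $t$ of a martingale with bracket $\int_0^t\Gamma(X_s)ds$. Hence
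$$\hat{\mathbb E}_pS_t(f)^2\le t\,\hat{\mathbb E}_p\Gamma(0),\qquad\hat{\mathbb E}_pS_t(f)^4\lesssim\hat{\mathbb E}_p\Big(\int_0^t\Gamma(X_s)ds\Big)^2+\|f\|_\infty^4.\tag{2.6}$$
The environment may include further independent random variables.

## 3. The near-critical scaling limit

Let $\mathcal B_R$ be the rescaled graph formed by the open edges with an endpoint at distance less than $RC_{\rm chem}r^2$ from $0$.

**Proposition 3.1.** *Let $p$ have parameter $\lambda\in\mathbb R$, and let $R,\delta>0$. On spaces of mass at least $\delta$, $\mathsf mr^2$ times the law of $\mathcal B_R$ converges weakly to the $\mathbb N_\lambda$-law of $\mathcal T_R$. On such spaces, outside an event of probability $o(r^{-2})$, both the rescaled resistance metric of $\mathcal B_R$ and the rescaled distance of the whole cluster agree with the metric of $\mathcal B_R$ up to $o(1)$.*

*Proof.* *Step 1: $p=p_c$.* Pivotal distance vanishes on each 2-edge-connected component. By Theorem 2.4, all these components therefore have diameter $o(r^2)$. Every simple path from $x$ to $y$ stays in the chain of components between them, so its height exceeds $\max(\mathsf d(0,x),\mathsf d(0,y))$ by at most $o(r^2)$. Truncating to the ball thus changes distances and resistances by $o(r^2)$, and the claim follows from Theorem 2.4.

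*Step 2: likelihood ratios.* For $\lambda\in\mathbb C$ put $q=p_c(1+\lambda/(C_{\rm piv}r^2))$ and
$$\mathcal L_\lambda=(q/p_c)^{N_o}\big((1-q)/(1-p_c)\big)^{N_c},$$
where $N_o$ and $N_c$ count the open and closed edges explored to find $\mathcal B_R$. For real $\lambda$ this is the density of the law of $\mathcal B_R$.

If the mass is at most $M$, then $N_o+N_c\lesssim Mr^4$. Since $|1+w|^2=1+2\Re w+|w|^2$, we get $|\mathcal L_\lambda|^2\le C\mathcal L_{2\Re\lambda}$, locally uniformly in $\lambda$. Lemma 2.1(a) and Markov's inequality give
$$\mathbb E_{p_c}\big[|\mathcal L_\lambda|^2;\ \delta\le\text{mass}\le M\big]\le Cr^{-2}.\tag{3.1}$$
For real $\lambda$, the mass exceeds $M$ with probability $O(1/(Mr^2))$. By Cauchy–Schwarz, tightness and events of probability $o(r^{-2})$ transfer from $p_c$ to every real $\lambda$. Applied to $\mathcal B_{2R}$, this proves the second assertion. Also, all subsequential limits are absolutely continuous with respect to $\mathbb N_0$. Their measures have full support, so it suffices to identify the distances and positions of finitely many sampled points.

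*Step 3: $\lambda<0$.* Delete each edge of a critical cluster with probability $|\lambda|/(C_{\rm piv}r^2)$. Sample finitely many vertices, and fix geodesics between them and the root. The deleted bridges on these geodesics converge to Poisson cuts of rate $|\lambda|$.

The number of other deleted edges on the geodesics is tight. In a bridgeless graph of diameter $k$, every edge lies on a cycle of length at most $2k+1$. So each of these edges has a detour of length $o(r^2)$, which survives with probability $1-o(1)$. The sampled vertices that remain attached to the root, with their positions and distances, therefore converge to those of the cut tree. By (T1), the limit is $\mathbb N_\lambda$.

*Step 4: all $\lambda$.* Let $F$ be bounded, continuous, and supported on masses in $[\delta,M]$. The polynomials $\lambda\mapsto\mathsf mr^2\,\mathbb E_{p_c}[\mathcal L_\lambda F]$ are locally uniformly bounded by (3.1). They converge to $\mathbb N_\lambda[F]$ for $\lambda<0$, and this function is entire by (T1). Vitali's theorem gives locally uniform convergence on $\mathbb C$. ∎

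## 4. Renormalization at the correlation length

In this section $r$ is an integer and $\xi(p)=r$. Fix $s\in(0,1)$, and *sprinkle* each edge independently with probability $s/n$. Let $\omega'$ be the union of $\omega$ and the sprinkled edges. It is Bernoulli percolation with a parameter $p'\le p+s/n$.

Call $x$ *$(D,M)$-large* if its $\omega$-cluster within $x+\Lambda_{Dr}$ has at least $Mn^2$ vertices. Write $\Lambda=\Lambda_{(D+2)r}$.

### 4.1. A disconnection inequality

**Lemma 4.1.** *For independent bond percolation on a finite graph and disjoint vertex sets $U,V$,*
$$\mathbb P(U\not\leftrightarrow V)\le\exp\big(-\mathbb E\,\#\{\text{clusters meeting both }U\text{ and }V\}\big).$$

*Proof.* List $U$ as $x_1,x_2,\dots$, and let $K_i$ be the union of the clusters of $x_1,\dots,x_{i-1}$. For a set $K$, let $f_i(K)$ be the probability that $x_i$ is connected to $V$ off $K$. Both $f_i(K_i)$ and $\{K_i\cap V=\emptyset\}$ are decreasing in the configuration. By Harris's inequality,
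$$\mathbb P(x_i\leftrightarrow V\mid K_i\cap V=\emptyset)\ge\mathbb Ef_i(K_i)=\mathbb P(x_i\notin K_i,\ x_i\leftrightarrow V).$$
The right sides sum to the expected number of clusters meeting both sets. Multiply the complementary conditional probabilities. ∎

### 4.2. Disjoint paths and a weak Poincaré inequality

**Proposition 4.2.** *Fix $D\ge D_*$ and $\eta,\zeta\in(0,1)$. There are $M,\beta>0$ such that, for large $r$, the following holds with probability at least $1-\zeta$. Any two disjoint sets of at least $\eta r^{d-2}$ vertices of $\Lambda_{2r}$, all $(D,M)$-large, are joined by at least $\beta r^{d-6}$ edge-disjoint $\omega'$-open paths in $\Lambda$.*

*Proof.* *Step 1: cells.* Take a ghost set of intensity $h/n^2$, with $h$ small, and put $M=h^{-2}$. Let $S$ be the union of the $\omega$-clusters in $\Lambda$ that contain a ghost. Couple critical percolation below $\omega$ in the standard way, and call its clusters in $\Lambda\setminus S$ *fresh*. For a fresh cluster $O$, let $\deg O$ count the sprinkled edges from $O$ to $S$.

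We claim that there is $C_1$, independent of $h$, such that with probability at least $1-\zeta/2$:

- (a) $\sum_{x,y\in S}\tau(x,y)\le C_1r^{d-2}$.
- (b) At most $C_1hr^{d-6}$ clusters of $S$ have $n^2$ or more vertices, and the others have total size at most $C_1hr^{d-2}$.
- (c) At most $C_1hr^{d-2}$ large vertices of $\Lambda_{2r}$ lie outside $S$.
- (d) $\sum_O\deg O\,(\deg O-1)\le C_1r^{d-6}$.

It suffices to bound expectations. For (a), take paths from $x$ and $y$ to $G$. If they are disjoint, or if their first meeting along the path from $y$ comes after $n$ steps of either path, there are two edge-disjoint $n$-arms. Otherwise BK applies at that meeting point. So
$$\mathbb P(x,y\leftrightarrow G)\lesssim n^{-2}+n^{-1}(\tau*\tau)(x,y),$$
and summing against $\tau$ gives (a). For (b), sum Lemma 2.1(b) over the ghosts. For (c), use the same lemma and note that a large vertex misses $S$ with conditional probability at most $e^{-1/h}$. Given $S$, the sum in (d) has mean at most $Cn^{-2}\sum_{x,y\in S}\tau(x,y)$.

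By cutting spanning trees, partition each cluster of $S$ with at least $n^2$ vertices into connected *cells* of size at most $Cn^2/h$, all but one having size at least $n^2/h$. There are at most $2C_1hr^{d-6}$ cells.

*Step 2: one colouring.* Condition on $G$, on $S$, and on the $\omega$-states of the edges meeting $S$, and assume (a). Colour the cells red, blue or grey, and let $S_1,S_2$ be the unions of the red and of the blue cells. Call the colouring *admissible* if
$$|S_i\cap\Lambda_{2r}|\ge\tfrac12\eta r^{d-2}\quad(i=1,2),\qquad|S\setminus(S_1\cup S_2)|\le\beta_1r^{d-2}.$$
A *link* is a path in $\Lambda$ from $S_1$ to $S_2$ whose first and last edges are sprinkled and whose remaining part lies in a fresh cluster. A single sprinkled edge is allowed. We find $\beta_1,c_1>0$, independent of $h$, such that an admissible colouring has no link with conditional probability at most $\exp(-c_1r^{d-6})$.

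Let $S(b)=\{x\in S:\sum_{y\in S}\tau(x,y)\le b\}$, so that $|S\setminus S(b)|\le C_1r^{d-2}/b$. Comparing an arbitrary $w$ with its nearest point in $S(b)$ gives
$$\sup_{w\in\mathbb Z^d}\sum_{y\in S(b)}\tau(w,y)\lesssim b.\tag{4.1}$$
Put $b_1=4C_1/\eta$ and $b_2=C_1/\beta_1$, with $\beta_1\le\eta/4$. Define
$$A_i=S_i\cap S(b_1)\cap\Lambda_{2r},\qquad\hat S_i=S_i\cap S(b_2),\qquad W=S\setminus(\hat S_1\cup\hat S_2).$$
Then $|A_i|\ge\eta r^{d-2}/4$ and $|W|\le2\beta_1r^{d-2}$.

Let $J$ be the sum, over $x\in\hat S_1$ and $y\in\hat S_2$, of the probability that an independent critical percolation joins $x$ to $y$ in $\Lambda$ by a path with interior outside $S$. Every path from $A_1$ to $A_2$ in $\Lambda$ either visits $W$ or contains such a subpath. Thus (2.2), BK and (4.1) give
$$\eta^2r^{d-2}\lesssim\sum_{x\in A_1,\,y\in A_2}\mathbb P_{p_c}(x\leftrightarrow y\text{ in }\Lambda)\lesssim b_1^2\,(|W|+J).$$
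Fix $\beta_1$ small enough that this forces $J\ge\beta_1r^{d-2}$.

Now form an auxiliary graph from $\Lambda\setminus S$. Replace each edge from $\hat S_i$ to $\Lambda\setminus S$ by a pendant edge ending at a new *terminal* of type $i$. Replace each edge between $\hat S_1$ and $\hat S_2$ by an isolated edge with a terminal of each type. Open the new edges with probability $q=s_1/n$, where $s_1\le s$, and the others with probability $p_c$.

For a cluster with $j$ and $k$ terminals of the two types,
$$\mathbf 1_{\{jk\ge1\}}\ge jk-\binom j2k-j\binom k2 .$$
The expected number of connected pairs of terminals of different types is at least $q^2J$. By the tree-graph inequality and (4.1), the expected number of connected triples is at most $Cq^3b_2^3|\Lambda|$. The expected number of clusters containing both types is therefore at least
$$\big(s_1^2\beta_1-C_Ds_1^3b_2^3\big)\,r^{d-6}.$$
Choose $s_1$ small and apply Lemma 4.1. A connection between the two types yields a link in the natural coupling, which proves the claim of this step.

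*Step 3: all cuts.* Choose $h$ with $3^{2C_1h}<e^{c_1}$ and $3C_1h\le\beta_1$. By a union bound, with probability at least $1-\zeta$, properties (a)–(d) hold and every admissible colouring has a link.

Suppose that a set $F$ of fewer than $\beta r^{d-6}$ edges separates two sets $U,V$ as in the statement. Colour a cell grey if it contains an endpoint of an edge of $F$, or if a sprinkled edge joins it to a fresh cluster containing such an endpoint. By (d) and Cauchy–Schwarz, there are at most $4|F|+(2|F|C_1r^{d-6})^{1/2}$ grey cells. For small $\beta$, their total size is at most $C_1hr^{d-2}$.

Colour each remaining cell red if it is connected to $U$ in $\omega'\setminus F$ within $\Lambda$, and blue otherwise. By (b) and (c), this colouring is admissible. But a link would avoid $F$ and join red to blue, a contradiction. Menger's theorem completes the proof. ∎

Let $\mathcal E_\Lambda(u)$ be the sum of $(u(x)-u(y))^2$ over the $\omega'$-open edges of $\Lambda$.

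**Corollary 4.3.** *Fix $D\ge D_*$ and $\eta,\zeta\in(0,1)$. There are $M,K$ such that, for large $r$, the following holds with probability at least $1-\zeta$. For every $u:\Lambda\to\mathbb R$ there is an interval $I$ with*
$$|I|^2\le Kr^{8-d}\,\mathcal E_\Lambda(u)$$
*that contains $u(x)$ for all but at most $\eta r^{d-2}$ of the $(D,M)$-large $x\in\Lambda_{2r}$.*

*Proof.* By BK, Lemma 2.1(b) and Markov's inequality, we may assume that at most $Cr^{d-4}$ vertices of $\Lambda$ are midpoints of $\omega'$-open simple paths of length $2n$. Any $k=\lceil\beta r^{d-6}\rceil$ edge-disjoint simple open paths then have total length at most $C'r^{d-4}$.

Apply Proposition 4.2, with $\eta/2$ and $\zeta/2$, to the $\lceil\eta r^{d-2}/2\rceil$ large vertices with the lowest values of $u$ and to as many with the highest values. If there are too few large vertices, there is nothing to prove. Otherwise let $I$ be the closed interval between the two groups of values. Cauchy–Schwarz gives $k|I|\le(C'r^{d-4}\mathcal E_\Lambda(u))^{1/2}$. ∎

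### 4.3. Good boxes and the percolation probability

**Lemma 4.4.** *We have $\limsup\mathsf mn\,\theta(p)\le2$. Moreover, for each $\eta>0$, all large enough $D$, and every $M$:*

*(a) With probability tending to one, $Q_0$ contains at least $(2-\eta)r^{d-2}/\mathsf m$ vertices that are $(D,M)$-large.*

*(b) $\limsup\mathsf mn\,\mathbb P_p(0\in\mathscr C_\infty,\ 0\text{ is not }(D,M)\text{-large})\le\eta$.*

*Proof.* By Proposition 3.1, Lemma 2.1(c) and (T2), $\mathsf mn$ times the probability of reaching rescaled height $R'$ tends to $2/(1-e^{-R'})$. This gives the first claim.

Let $U_D$ be the event that the points of $\mathcal T$ whose ancestral lines are mapped into $(-D,D)^d$ have infinite mass. By (T2), the labelled Yule tree is a branching Brownian motion. It survives with positive probability when killed outside a cube whose principal Dirichlet eigenvalue is below the branching rate. Applying this to the many particles alive at a large time shows that $\mathbb N_1(U_D)\to2$.

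Let $E_R$ be the increasing event that at least $Mn^2$ vertices are reached from $0$ by open paths of at most $Rn$ steps inside $\Lambda_{Dr}$. Geodesics converge to ancestral lines, so Proposition 3.1 gives, for every $R'$,
$$\liminf_{R\to\infty}\liminf_{r\to\infty}\ \mathsf mn\,\mathbb P_p(E_R,\ \text{rescaled height}>R')\ge\mathbb N_1(U_D).$$
Lemma 2.3 now gives (a). Subtracting from the probability of reaching height $R'$ and letting $R'\to\infty$ gives (b). ∎

Fix $D_0\ge D_*$ for which (a) holds with $\eta=1$. Consider parameters $(D,M,\eta,K)$ with $D\ge D_0$ and $\eta<1/(2\mathsf m)$. Call $z\in\mathbb Z^d$ *good* if the event of Corollary 4.3, translated by $rz$, holds and $Q_z$ contains at least $r^{d-2}/\mathsf m$ vertices that are $(D_0,M)$-large. Given $u$, write $I_z$ for the corresponding interval. Counting exceptional vertices in the box with the larger $M$ shows the following.

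**(O)** If $z,z'$ are equal or nearest neighbours and both are good, possibly for different parameters, then their intervals intersect.

Goodness has a range of dependence determined by $D$ alone. For fixed $D$ and $\eta$, its probability can be made arbitrarily close to one. The usual Peierls argument [LSS, AP] then gives two facts, uniformly in $r$.

- There is a unique infinite good component $\mathcal G$, and its density is as close to one as we wish.
- If $[z]$ is the nearest point of $\mathcal G$ to $z$, with ties broken lexicographically, then $[0]$ and $[e_i]$ are joined by a good path inside $\Lambda_\varrho$, where $\varrho$ has an exponential tail.

**Proposition 4.5.** *As $p\downarrow p_c$, $\theta(p)\sim2/(\mathsf m\,\xi(p)^2)$.*

*Proof.* Take $u$ constant on $\omega'$-clusters, with different values on different clusters. By (O), the intervals $I_z$ for $z\in\mathcal G$ all equal the same point. The corresponding cluster is infinite, and it contains all but $\eta r^{d-2}$ of the large vertices in each such $Q_z$. Lemma 4.4(a) gives $\liminf\mathsf mn\,\theta(p')\ge2$ for every $s>0$. Combine this with the upper bound of Lemma 4.4, use monotonicity of $\theta$, and let $s\downarrow0$. ∎

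## 5. The scaling function

Let $Y$ be Brownian motion on $\mathcal T$ started at $o$. This is the minimal diffusion with Dirichlet form $\int|f'|^2$ on $L^2(\nu)$, the integral being with respect to length. Define
$$\mathcal F(T)=\mathbf E_1\,\mathsf d(o,Y_T),\qquad\mathsf c=\mathbf E_0\,\mathsf d(o,Y_1).$$
These equal $\mathbf E_1|\Phi(Y_T)|^2$ and $\mathbf E_0|\Phi(Y_1)|^2$, and they do not depend on $d$ or $L$. Under $\mathbf P_0$ the tree has one end, so $Y$ is recurrent and does not explode.

**Proposition 5.1.** *Under $\mathbf P_1$, $Y$ does not explode. Theorem 1.3 holds, and $\mu^2\int_0^\infty e^{-\mu T}\mathcal F(T)dT\to2/3$ as $\mu\downarrow0$.*

*Proof.* *Step 1: conductances.* Let $\mathbf e$ be an independent exponential time of rate $\mu$. Put
$$\mathsf C=\inf\Big\{\int|f'|^2+\mu\int f^2d\nu\Big\},\qquad\mathsf M=\int P_x(Y\text{ hits }o\text{ before }\mathbf e)\,\nu(dx),$$
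where the infimum is over compactly supported $f$ with $f(o)=1$.

Test with the function that decreases linearly from $1$ to $0$ between heights $0$ and $1$ along the lines reaching height $2$, and is locally constant elsewhere. This bounds $\mathsf C$ by $\mu\nu(\mathcal T_2)$ plus the number of points at height $1$ with descendants at height $2$. Hence $\mathbb N_{\pm1}[\mathsf C]<\infty$.

Glue trees $\mathcal T',\mathcal T''$ at their roots, and start $Y$ there. By the network laws, $Y_{\mathbf e}\in\mathcal T''$ with probability $\mu\mathsf M''/(\mathsf C'+\mathsf C'')$. Also, $Y$ explodes in $\mathcal T''$ before $\mathbf e$ with probability $(\mathsf C''-\mu\mathsf M'')/(\mathsf C'+\mathsf C'')$.

If explosion from $o$ has positive probability, then the integral over $z$ of $P_o(Y\text{ explodes above }z\text{ before }\mathbf e)$ is infinite. By (T3), its $\mathbb N_1$-integral is at most $2\,\mathbb N_1[\mathsf M]\le2\,\mathbb N_1[\mathsf C]/\mu<\infty$. So there is no explosion, and $\mathsf C=\mu\mathsf M$.

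*Step 2: the Laplace transform.* Write $\mathsf d(o,Y_{\mathbf e})$ as the length of the set of $z$ below $Y_{\mathbf e}$. By (T3),
$$2\mu^2\int_0^\infty e^{-\mu T}\mathcal F(T)\,dT=\iint\frac{\mathsf C'\mathsf C''}{\mathsf C'+\mathsf C''}\,\mathbf 1_{\{\text{not both bounded}\}}\,d\mathbb N_1\,d\mathbb N_1.\tag{5.1}$$
This is at most $4\,\mathbb N_1[\mathsf C]$. Put $v_\pm(s)=\mathbb N_{\pm1}[1-e^{-s\mathsf C}]$. These functions are positive, concave, and $C^1$ on $[0,\infty)$. Writing $1/(\mathsf C'+\mathsf C'')=\int_0^\infty e^{-s(\mathsf C'+\mathsf C'')}ds$ and using (T2) turns (5.1) into (1.2).

*Step 3: the equation.* Replace $\nu$ by the marks of (T4), each given mass $1/\kappa$, and call the resulting conductance $\mathsf C_\kappa$. Given that there is a mark, $\mathsf C_\kappa=1/(\ell+1/\mathsf C_*)$. Here $\ell$ is exponential with rate $a/2+\kappa/a$. The variable $\mathsf C_*$ equals $\mu/\kappa$ at a death, and is the sum of two independent copies of $\mathsf C_\kappa$ at a birth. Integration by parts in $\ell$ shows that $\varphi(s)=\mathbb E e^{-s\mathsf C_\kappa}$ satisfies
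$$s\varphi''=\tfrac a2(\varphi-\varphi^2)+\tfrac\kappa a(\varphi-e^{-s\mu/\kappa}).$$
Thus $v_\kappa=a(1-\varphi)=\mathbb N_\lambda[1-e^{-s\mathsf C_\kappa}]$ satisfies
$$sv_\kappa''=\tfrac12v_\kappa^2-\lambda v_\kappa-\kappa(1-e^{-s\mu/\kappa}).$$

As $\kappa\to\infty$, the free and wired conductances of each ball converge, because the measures converge weakly. Both limits tend to $\mathsf C$ as the radius grows: the wired ones by definition, and the free ones because they lie between $\mathsf C$ and quantities increasing to $\mu\mathsf M=\mathsf C$. So $\mathsf C_\kappa\to\mathsf C$. Trees of height at most $\epsilon$ contribute at most $s\mu\,\mathbb N_\lambda[\nu(\mathcal T_\epsilon)]$ to $v_\kappa$, and the remaining trees have finite measure. Hence $v_\kappa\to v_\pm$, and (1.1) follows.

*Step 4: uniqueness.* A positive concave solution satisfies $0\le sv'\le v$ and $v^2\lesssim1+s$. For two solutions with the same sign in (1.1), the Wronskian $w=v_1'v_2-v_1v_2'$ is bounded and satisfies
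$$sw'=(v_1-v_2)\big(\tfrac12v_1v_2+\mu s\big).$$
On a maximal interval where $v_1>v_2$, the function $w$ starts nonnegative and strictly increases. A finite right endpoint would require $w\le0$ there. If the interval is infinite, then $v_1/v_2$ increases, so $w'$ is eventually bounded below by a positive constant. Both cases are impossible.

*Step 5: small $\mu$.* As $\mu\downarrow0$, $\mathsf C$ decreases to the conductance to infinity. This is positive exactly on unbounded trees, since the Yule tree is transient. The limit $v$ of $v_+$ therefore solves $sv''=v^2/2-v$, with $v(0)=0$ and $v(\infty)=2$. By dominated convergence, (5.1) tends to $\int v'^2$. Multiplying the equation by $2v'$ and integrating gives
$$\int_0^\infty v'^2\,ds=\Big[sv'^2-\tfrac13v^3+v^2\Big]_0^\infty=\frac43.\qquad∎$$

## 6. Within the correlation length I: Convergence in law

**Proposition 6.1.** *Let $p>p_c$ have parameter $\lambda\in\{0,1\}$. Under $\hat{\mathbb P}_p$, the balls $\mathcal B_R$ converge in law to the balls of a tree with law $\mathbf P_\lambda$. Jointly with them, the quenched law of*
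$$\big(r^{-1}X_{C_{\rm res}C_{\rm vol}r^6T}\big)_{T\ge0}$$
*converges to the quenched law of $\Phi(Y)$.*

*Proof.* Let $\lambda=1$. By Proposition 4.5 and (T2), the event of reaching rescaled height $R'$ differs from $\{0\in\mathscr C_\infty\}$ by probability at most $(Ce^{-R'}+o(1))/n$. Proposition 3.1 and Lemma 2.1(c) give convergence of the balls.

Let $\lambda=0$. Lemma 2.2 bounds the law of $\mathcal B_R$ by the unconditioned law, weighted by the volume between heights $R$ and $2R$. By Proposition 3.1 and Lemma 2.1(a),(c), these dominating measures converge to
$$C\,\mathbb N_0\Big[\frac1R\int_R^{2R}Z_s\,ds;\ \cdot\ \Big]=C\,\mathbb N_0[Z_R;\ \cdot\ ],$$
with $C$ independent of $R$. So the laws are tight, and each subsequential limit is $\phi\,\mathbf P_0$ for a bounded density $\phi$.

The measure $\hat{\mathbb P}_p$ satisfies the mass-transport principle. This passes to the limit, by testing with continuous transports of bounded range that are supported where the surrounding ball has bounded mass. The measure $\mathbf P_0$ satisfies the same principle by (T5). Comparing the two identities shows that $\phi$ is unchanged by re-rooting at $\nu$-almost every point. The mixing in (T5) gives $\phi=1$.

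In both cases, the comparison of metrics in Proposition 3.1 also holds under $\hat{\mathbb P}_p$. We now use Croydon's theorem [Cr, Section 7]: if finite measured networks with their resistance metrics and spatial maps converge in the GHPf topology to a compact real tree whose measure has full support, then the images of the associated walks converge in law. Apply it to $\mathcal B_R$, with the height as an extra spatial coordinate. The walks on $\mathcal B_R$ and on $\mathscr C$ agree until height $R/2$ is reached. Since $Y$ does not explode, we may let $R\to\infty$. ∎

**Lemma 6.2.** *Let $r$ be an integer and $\xi(p)=r$. Let $F^{(r)}(\omega)$ be uniformly bounded. Suppose that under $\hat{\mathbb P}_p$ it converges, jointly with the balls, to a function $F$ of the limiting labelled tree. Then*
$$\frac1{\theta(p)r^d}\sum_{x\in Q_0\cap\mathscr C_\infty}F^{(r)}_x\longrightarrow\mathbf E_1F\qquad\text{in }L^1(\mathbb P_p).$$

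*Proof.* With $x_0=o$ and $k\ge1$, consider the functionals
$$P=\int\prod_{0\le i<j\le k}\big(R_{ij}-\mathsf d(x_i,x_j)\big)_+\prod_{i=1}^kf_i(\Phi(x_i))\,\nu(dx_i),$$
where $R_{ij}>0$ and the $f_i\ge0$ are bounded and continuous. Countably many of them determine the labelled measured tree, by Gromov's reconstruction theorem. Hence the span of the nonempty products of functions $1-e^{-P}$ is dense in $L^1(\mathbb N_1)$.

The discrete version of each product is increasing and satisfies the hypothesis of Lemma 2.3. Its average over $Q_0$, divided by $\theta(p)$, therefore has variance tending to zero. Its mean converges by Proposition 3.1, with Lemma 2.1(c) controlling small masses.

Approximate $F\mathbf 1_{\{\text{unbounded}\}}$ within $\epsilon$ in $L^1(\mathbb N_1)$ by such a linear combination. By Propositions 3.1, 4.5 and 6.1, the two discrete averages differ by at most $\epsilon/2+o(1)$ in $L^1$. ∎

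## 7. Within the correlation length II: Uniform integrability

**Proposition 7.1.** *Along any sequence with $r\to\infty$ and $0<p-p_c\lesssim1/n$, the variables $|X_t|^2/(n+t/n^2)$, $t\ge0$, are uniformly integrable under $\hat{\mathbb P}_p$.*

In this section $G$ is a ghost set of intensity $n^{-2}$. Let $H$ be the set of vertices of $\mathscr C_\infty$ that lie on an open simple path between two distinct ghosts.

### 7.1. An approximate coordinate

**Lemma 7.2.** *There is a function $\psi$ on $\mathscr C_\infty$, with $\psi(x)-x_1$ stationary, such that:*

*(a) Across an open edge, $\psi$ changes by at most $C/r$, and it changes only if both endpoints lie in $H$.*

*(b) $\hat{\mathbb P}_p(|\psi(0)|>kr)\le Ce^{-ck}$.*

*Proof.* Put $\psi_0(x)=\inf_y\{y_1+K\mathsf d(x,y)/r\}\le x_1$. If $\psi_0(0)<-kr$ with $k\ge1$, then for some $j\ge1$ the ball $B(0,jn)$ contains a point of norm at least $(k+K(j-1))r$. By (2.4) and (2.1), this has probability at most $n^{-1}e^{Cj-c(k+K(j-1))}$.

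By Lemmas 2.2 and 2.1(a) and Cauchy–Schwarz, its $\hat{\mathbb P}_p$-probability is at most $e^{C'j-c(k+K(j-1))/2}$. For large fixed $K$, summing over $j$ gives an exponential tail for $\psi_0(0)/r$. The function $\psi_0$ is $K/r$-Lipschitz in $\mathsf d$.

Each component of $\mathscr C_\infty\setminus H$ is adjacent to exactly one vertex of $H$. Indeed, no single vertex separates two distinct vertices of $H$ from $G$ within $H$. If a component had two such neighbours, Menger's theorem would give a simple path between ghosts passing through it.

Let $\pi(x)$ be that neighbour, with $\pi(x)=x$ on $H$, and set $\psi=\psi_0\circ\pi$. Then (a) holds. Since $\mathsf d(0,\pi(0))\le\mathsf d(0,G)$, it remains to prove an exponential tail for $\mathsf d(0,G)/n$.

We use thin levels, as in [KN]. Let $E_j$ be the event that $\partial B(0,2jn)\neq\emptyset$ and $B(0,2jn)$ contains no ghost. Given $E_j$, explore the next $n$ levels. If one has at most $\delta n$ vertices, then from the first such level the exploration continues for $n$ more levels with probability at most $C\delta\le1/2$. Otherwise these levels are free of ghosts with probability at most $e^{-\delta}$. Hence $\mathbb P_p(E_j)\lesssim n^{-1}e^{-cj}$.

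Given $E_j$, the expected number of further vertices explored before the first ghost is at most $n^2$. Averaging the first bound of Lemma 2.2 over the next $n$ levels gives
$$\hat{\mathbb P}_p\big(\mathsf d(0,G)>(2j+1)n\big)\le n^{-1}n^2\,\mathbb P_p(E_j)\lesssim e^{-cj}.\qquad∎$$

### 7.2. Regular backbone points

Let $H^+$ be the set of $x\notin G$ with two $2n$-arms that meet only at $x$. Then $H\subset H^+\cup G$. For $\delta>0$ let
$$H_\delta=\big\{x\in H^+:\ |B(x,n)|\ge\delta n^2,\ \ |B(x,2n)\cap H^+|\le n/\delta\big\}.$$

**Lemma 7.3.** *We have $\hat{\mathbb P}_p(0\in H^+)\lesssim1/n$ and $\hat{\mathbb P}_p(0\in H^+\setminus H_\delta)\le\epsilon(\delta)/n$, where $\epsilon(\delta)\to0$ as $\delta\to0$.*

*Proof.* We first work under $\mathbb P_p$. By BK, $\mathbb P_p(0\in H^+)\lesssim n^{-2}$. By (2.3) and Lemma 2.1(c),
$$\mathbb P_p(0\in H^+,\ |B(0,n)|<\delta n^2)\lesssim\sqrt\delta\,n^{-2}.$$

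Call a pair of $n$-arms from $0$, meeting only at $0$, a *witness* $\gamma$. It consists of at most $2n$ open edges and two ghost marks. Some witness is present with probability $O(n^{-2})$. Order any fixed family of possible witnesses, and condition on the first one present. By Harris's inequality, the remaining variables are stochastically dominated by their product law.

Put $\Sigma(\gamma)=\sum_{w,w'\in\gamma}(\tau_n*\tau_n)(w,w')$. If $0\in H^+$, truncating its arms gives a witness, and an $n$-arm continues from every point of that witness. By BK, the probability that such a witness contains $w$ and $w'$ is at most
$$Cn^{-2}\big[\tau_n(0,w)\tau_n(w,w')+\tau_n(0,w')\tau_n(w',w)+\tau_n(0,w)\tau_n(0,w')\big].$$
Sum this against $(\tau_n*\tau_n)(w,w')$, using $\sum_w\tau_n(0,w)\lesssim n$ and the boundedness of $\tau*\tau*\tau$. By Markov's inequality, outside an event of probability $C/(Kn^2)$, if $0\in H^+$ then some witness with $\Sigma(\gamma)\le Kn$ is present. Condition on the first such witness.

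For $y\in(B(0,2n)\cap H^+)\setminus\gamma$, follow the two arms from $y$. Stop each when it meets $\gamma$, ends, or has made $n$ steps. The expected number of $y$ for which both stop on $\gamma$ is at most $\Sigma(\gamma)$.

In every other case there are, edge-disjointly and off $\gamma$, an $n$-arm from $y$ and a path of at most $3n$ steps from $\gamma$ to $y$. This is clear if exactly one arm stops on $\gamma$. If neither does, follow a geodesic from $0$ to $y$ from its last visit to $\gamma$ until it meets one of the stopped arms, and then follow that arm to $y$. These cases contribute at most $C|\gamma|\cdot n\cdot n^{-1}\lesssim n$.

So the conditional mean of $|B(0,2n)\cap H^+|$ is at most $C(K+1)n$. Taking $K=\delta^{-1/2}$ gives
$$\mathbb P_p(0\in H^+\setminus H_\delta)\lesssim\sqrt\delta\,n^{-2}.$$

Finally, condition on the first witness of any kind. Every vertex of $B(0,10n)$ is reached from $\gamma$ by at most $10n$ edges off $\gamma$. The tree-graph inequality bounds the conditional mean of $|B(0,10n)|^2$ by $C(|\gamma|^2n^2+|\gamma|n^3)$. Thus
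$$\mathbb E_p\big[|B(0,10n)|^2;\ 0\in H^+\big]\lesssim n^2 .$$
Both events in the lemma are determined by the exploration up to distance $5n$. Lemma 2.2 and Cauchy–Schwarz give the result. ∎

### 7.3. Proof of Proposition 7.1

Let $\mathscr E$ be the Dirichlet form of the environment process, and let $f$ be a stationary square-integrable function. For $x\in H_\delta$, comparison along geodesics gives
$$f(x)^2\le\frac2{\delta n^2}\sum_{y\in B(x,n)}f(y)^2+2n\sum_{e\subset B(x,n)\text{ open}}|\nabla f(e)|^2 .$$
Each vertex lies in at most $n/\delta$ of these balls. Mass transport, Cauchy–Schwarz and $\hat{\mathbb P}_p(0\in H_\delta)\lesssim1/n$ give
$$\big(\hat{\mathbb E}_p[f(0);\,0\in H_\delta]\big)^2\le C_\delta\,n\,\big(n^{-3}\,\hat{\mathbb E}_pf(0)^2+\mathscr E(f)\big).$$

By the variational formula for the resolvent, $V=\mathbf 1_{H_\delta}$ satisfies $\int_0^\infty e^{-s/n^3}\,\hat{\mathbb E}_p[V(X_0)V(X_s)]\,ds\le C_\delta n$. The second moment of $\int_0^{n^3}V(X_s)ds$ is therefore at most $C_\delta n^4$. By stationarity and Minkowski's inequality, for all $t$,
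$$\hat{\mathbb E}_p\Big(\int_0^tV(X_s)ds\Big)^2\le C_\delta\,n^2\,(n+t/n^2)^2.\tag{7.1}$$

Write $\nabla\psi=f_1+f_2$, where $f_1$ is the restriction to edges with both endpoints in $H_\delta$. By (2.6), (7.1) and Lemmas 7.2 and 7.3,
$$\hat{\mathbb E}_pS_t(f_1)^4\le C_\delta(n+t/n^2)^2,\qquad\hat{\mathbb E}_pS_t(f_2)^2\lesssim\big(\epsilon(\delta)+n^{-1}\big)\,t/n^2 .$$
The first coordinate of $X_t$ differs from $S_t(f_1)+S_t(f_2)$ by two terms distributed as $\pm\psi(0)$. After division by $(n+t/n^2)^{1/2}$, it is thus the sum of a variable bounded in $L^4$ and a variable that is arbitrarily small in $L^2$. The other coordinates follow by symmetry. ∎

**Corollary 7.4.** *If $p>p_c$ has parameter $\lambda\in\{0,1\}$ and $T>0$, then*
$$r^{-2}\,m_p(C_{\rm res}C_{\rm vol}r^6T)\longrightarrow\mathbf E_\lambda\,\mathsf d(o,Y_T)\in(0,\infty).$$
*The function $\mathcal F$ is nondecreasing and concave, and $\mathcal F(T)/T\to2/3$. Under $\mathbf P_1$, the variables $|\Phi(Y_T)|^2/T$, $T\ge1$, are uniformly integrable.*

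*Proof.* Combine Propositions 6.1 and 7.1. Monotonicity, concavity and uniform integrability pass to the limit. By concavity $\mathcal F(T)/T$ has a limit, which Proposition 5.1 identifies. ∎

## 8. Beyond the correlation length: The lower bound

**Proposition 8.1.** $\displaystyle\liminf_{p\downarrow p_c}\ \sigma^2(p)\,t_*(p)/\xi(p)^2\ge\frac2{3d}$.

*Proof.* Use the setting of Section 4, and write $t_*=t_*(p)$. We show that, for every $s>0$,
$$\liminf_{r\to\infty}\frac{2t_*\,\bar{\mathbf a}(p')}{r^2\,\theta(p)}\ge\frac2{3d}.\tag{8.1}$$
The proposition then follows from monotonicity of $\bar{\mathbf a}$ and Proposition 4.5, on letting $s\downarrow0$.

We may pass to a subsequence on which the left side converges to a finite limit, so that $\bar{\mathbf a}(p')\lesssim r^{-6}$. Choose $u$ in (2.5), for $\omega'$, with energy at most $\bar{\mathbf a}(p')+r^{-7}$. For each fixed $D$ we have $\mathbb E\,\mathcal E_\Lambda(u)\lesssim r^{d-6}$. Hence, for any fixed parameters of goodness,
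$$\mathbb E\big[|I_z|^2;\ z\text{ good}\big]\lesssim r^2.\tag{8.2}$$

*Step 1: a coarse function.* Fix parameters for which the two Peierls facts of Section 4.3 hold. Let $g_r(z)$ be $r^{-1}$ times the left endpoint of $I_{[z]}$. This endpoint is a value of $u$ near $r[z]$. So $g_r(z)-z_1$ is stationary and integrable, and the increments of $g_r$ have mean $e_1$.

By (O), $|g_r(e_i)-g_r(0)|$ is at most twice the sum of $|I_z|/r$ over the good $z\in\Lambda_\varrho$. Hölder's inequality, (8.2) and the exponential tail of $\varrho$ bound the increments in $L^{3/2}$, uniformly in $r$.

Along a subsequence, $g_r-g_r(0)$ therefore converges in law to a field $g$ with stationary integrable increments of mean $e_1$. The mean ergodic theorem gives a random vector $\mathbf b$ with
$$\mathbb E\,\mathbf b=e_1,\qquad\mathbb E|g(z)-\mathbf b\cdot z|=o(|z|).\tag{8.3}$$

*Step 2: $u$ is close to the coarse function.* Start the $\omega$-walk at a uniform point of $Q_0$, conditioned to lie in the infinite $\omega$-cluster. Call this law $\tilde{\mathbb P}$. By Lemma 6.2, the density of its configuration tends to one in $L^1$. Writing $z(x)=\lfloor x/r\rfloor$, put
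$$\mathrm{err}(x)=\max_{\|y\|_\infty\le1}\big|u(x)/r-g_r(z(x)+y)\big|.$$
We claim that $\mathrm{err}(X_0)$ is tight.

Given $\epsilon>0$, choose $k$ such that $[0]\in\Lambda_k$ with probability at least $1-\epsilon$. Choose a second set of parameters of goodness, with intervals $I'_z$, in the following order. Take $D$ as in Lemma 4.4(b) with error $\epsilon$, take $\eta\le\epsilon$, and then take the probability of a bad site below $\epsilon/|\Lambda_k|$.

With probability $1-O(\epsilon)$ for large $r$, every site of $\Lambda_k$ is good for the second parameters and $u(X_0)\in I'_0$. By (O), a chain of intersecting intervals $I'_z$, $z\in\Lambda_k$, joins $I'_0$ to $I_{[0]}$. Their lengths divided by $r$ are tight, by (8.2). Together with Step 1, this proves the claim. By stationarity of the environment, $\mathrm{err}(X_t)$ has the same law as $\mathrm{err}(X_0)$ for every $t$.

*Step 3: comparison with the walk.* Fix $T\ge1$, and put $t=Tt_*$ and $\Delta=\lfloor(X_t-X_0)/r\rfloor$. Then
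$$\Big|\frac{u(X_t)-u(X_0)}r-\big(g_r(\Delta)-g_r(0)\big)\Big|\le\mathrm{err}(X_0)+\mathrm{err}(X_t).$$
Apply Lemma 6.2 to the quenched probability of each value of $\Delta$. Its hypothesis holds by Proposition 6.1, since $\Phi(Y_T)$ has a density. It shows that $(g_r-g_r(0),\Delta)$ converges under $\tilde{\mathbb P}$ to $(g,\lfloor\Phi(Y_T)\rfloor)$, with independent components.

By Corollary 7.4, along a sequence $T\to\infty$ the vector $\Phi(Y_T)/\sqrt T$ converges in law to a rotation-invariant vector $\mathcal Z$ with $\mathbb E|\mathcal Z|^2=2/3$. Let $r\to\infty$ and then $T\to\infty$. By (8.3) and Step 2,
$$\frac{u(X_t)-u(X_0)}{r\sqrt T}\Longrightarrow\mathbf b\cdot\mathcal Z,$$
with $\mathbf b$ and $\mathcal Z$ independent. The limit has second moment $\frac2{3d}\mathbb E|\mathbf b|^2\ge\frac2{3d}$.

On the other hand, (2.6) and $\omega\subset\omega'$ give
$$\tilde{\mathbb E}\,\frac{(u(X_t)-u(X_0))^2}{r^2T}\le\frac{2t_*\,(\bar{\mathbf a}(p')+r^{-7})}{r^2\,\theta(p)}.$$
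Fatou's lemma proves (8.1). ∎

## 9. Proof of the main results

*Proof of Theorem 1.1.* Consider a sequence with $p\downarrow p_c$ and $t\to\infty$. Passing to a subsequence, assume that $T=t/t_*(p)$ converges in $[0,\infty]$.

If the limit is positive and finite, apply Corollary 7.4 with $r=\xi(p)$, using monotonicity of $m_p$ and continuity of $\mathcal F$.

If $T\to0$, define $r$ by $t=C_{\rm res}C_{\rm vol}r^6$. Then $r\to\infty$ and $p$ has parameter $0$, so
$$m_p(t)\sim\mathsf c\,r^2=\mathsf c\,\xi(p)^2\,T^{1/3}.$$
Given any sequence $T_j\downarrow0$, we may choose $p_j\downarrow p_c$ so fast that $T_jt_*(p_j)\to\infty$ and also $m_{p_j}(T_jt_*(p_j))\sim\xi(p_j)^2\mathcal F(T_j)$. Comparing the two estimates gives $\mathcal F(T)\sim\mathsf c\,T^{1/3}$, which settles this case.

If $T\to\infty$, then for each fixed $T_0$ concavity eventually gives
$$d\sigma^2(p)\le\frac{m_p(t)}t\le\frac{m_p(T_0t_*(p))}{T_0t_*(p)}\sim\frac{\xi(p)^2}{t_*(p)}\cdot\frac{\mathcal F(T_0)}{T_0}.$$
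Let $T_0\to\infty$. By Proposition 8.1 and Corollary 7.4, $m_p(t)\sim\frac23\xi(p)^2T\sim\xi(p)^2\mathcal F(T)$. ∎

*Proof of Corollary 1.2.* The last display and Proposition 8.1 give $d\sigma^2(p)\sim\frac23\xi(p)^2/t_*(p)$, which is (a).

For fixed $t$, the quenched mean of $|X_t|^2$ is a bounded continuous function of $\omega$, because the jump rates and jump sizes are bounded. We may therefore let $p\downarrow p_c$ before $t\to\infty$ in Theorem 1.1. This gives (b). ∎
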